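\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\LR}{\mathit{LR}}
\newcommand{\LK}{\mathit{LK}}
\newcommand{\lr}{\leq_{\LR}}
\newcommand{\nlr}{\nleq_{\LR}}
\newcommand{\eqlr}{\equiv_{\LR}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\ud}{\overline{d}}
\newcommand{\seq}[1]{\langle #1\rangle}

\begin{document}

\title{Rigidity of the $\LR$ degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the partial order of the $\LR$ degrees, which is also that of the $\LK$ degrees, has no nontrivial automorphism. No definability assumption is made on the automorphism. Along the way we prove that if $B$ is low for $\Omega$ and $A\lr B$, then $A\oplus B\eqlr B$, and that the $\LR$ degree of any set computing $\emptyset''$ is the least upper bound of the low for $\Omega$ degrees below it.
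\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Nies \cite{nie:05} proposed two ways to compare oracles, one by their power to derandomize and one by their power to compress. (Here \emph{random} means Martin-L\"of random and $K$ is prefix-free complexity. See Downey and Hirschfeldt \cite{dh:10} for background and for standard facts quoted without reference.)

\begin{defn}[Nies \cite{nie:05}]
$A\lr B$ if every $B$-random set is $A$-random. $A\leq_{\LK}B$ if $K^B(u)\leq K^A(u)+O(1)$.
\end{defn}

\begin{thm}[Kjos-Hanssen, Miller and Solomon \cite{kms:12}]
\label{thm:kms}
$A\lr B$ if and only if $A\leq_{\LK}B$.
\end{thm}

The resulting partial order is called the \emph{$\LR$ degrees}. Its least element consists of the $K$-trivial sets \cite{nie:05}, and the sets above $\emptyset'$ are the almost everywhere dominating ones \cite{kms:12}. A basic global question about any degree structure is whether the ordering alone identifies each degree, that is, whether the structure is rigid. Slaman and Woodin \cite{sw:05} proved that every automorphism of the Turing degrees is induced by an arithmetical function, and a recent preprint of OpenAI \cite{oai:26} deduces from this that the Turing degrees are rigid.

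Those arguments rely on the join operation and on the countability of lower cones, and neither is available for $\lr$. The operation $\oplus$ is not even well defined on $\LR$ degrees: by the Posner--Robinson theorem, for a noncomputable $K$-trivial $A$ there is a $B$ with $A\oplus B\geq_T B'$. Uncountable lower cones were found by Barmpalias, Lewis and Soskova \cite{bls:08}, and it is known exactly where they occur. A set $X$ is \emph{low for $\Omega$} if $\Omega$ is $X$-random. Every $2$-random set is low for $\Omega$ \cite{nst:05}.

\begin{thm}[Miller \cite{mil:09}; Barmpalias and Lewis \cite{bl:11}]
\label{thm:bl}
$X$ is low for $\Omega$ if and only if there are only countably many $A\lr X$.
\end{thm}

A further obstacle is that an $\LR$ reduction is not an algorithm. Each application costs a multiplicative constant, so it cannot simply be iterated. Our main result is that rigidity holds nevertheless.

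\begin{thm}
\label{thm:main}
Every order automorphism of the $\LR$ degrees is the identity.
\end{thm}

In Section~\ref{sec:joins} we find intervals of $\LR$ degrees in which $\oplus$ is a join. In Section~\ref{sec:recover} we show how to recover a random set from a measurable ``label'', using a computation which tolerates a small proportion of errors. In Section~\ref{sec:auto} we deduce that an automorphism $\pi$ satisfies $B\lr\pi B$, provided that the images of the random extensions of $B$ are not too complicated. In the remaining sections we verify this hypothesis in three steps: for low for $\Omega$ sets, then (by a different route) for sets computing $\emptyset''$, and finally for all sets.

The plan of recovering a set from the image of an extension of it, removing the auxiliary parameters by cone avoidance, and then applying the inverse automorphism is taken from Kjos-Hanssen \cite{kjo:18} and from \cite{oai:26}. We do not use the results of those papers or of \cite{sw:05}. The error correction in Section~\ref{sec:recover} follows ideas of von Neumann \cite{vn:56} and of Blum, Luby and Rubinfeld \cite{blr:93}.

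We identify sets with elements of $2^\omega$, and finite objects with natural numbers, so that the code of a string is at least its length. We write $X[n]$ for the first $n$ bits of $X$, $\sqsubseteq$ for the initial segment relation, and $X+Y$ for bitwise addition modulo $2$. Lebesgue measure is $\mu$, and ``a.e.''\ refers to $\mu$. We write $f\lesssim g$ if $f\leq cg$ for a constant $c$, and $f\approx g$ if $f\lesssim g\lesssim f$. The interval $[A,B]$ consists of the sets $Y$ with $A\lr Y\lr B$, or of their degrees. If $\pi$ is an automorphism, then $\pi X$ denotes any set in the image of the degree of $X$, and $\pi$ \emph{fixes} $X$ if $\pi X\eqlr X$.

\section{Tails and Joins}
\label{sec:joins}

Fix a universal prefix-free oracle machine $U$, and assume that the program length, use and output of a computation are at most its running time. Let
\[
\m^X(u)=\sum_{U^X(p)=u}2^{-|p|},\qquad \Omega^X=\sum_u\m^X(u),\qquad \tau^X(n)=\sum_{u\geq n}\m^X(u).
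\]
We omit the superscript $\emptyset$. Since $\m^X\approx2^{-K^X}$, Theorem~\ref{thm:kms} says that $A\lr B$ if and only if $\m^A\lesssim\m^B$. We constantly use the fact that $f\lesssim\m^X$ whenever $f$ is summable and lower semicomputable in $X$. For example, $\sum_{\varphi(u)=v}\m^X(u)\lesssim\m^X(v)$ for every partial $X$-computable $\varphi$. Hence $\m^X(X[n])\approx\m^X(n)$ and $\tau^X(n)\approx\tau^X(8n)\gtrsim n^{-2}$. If $\Omega^X_t$ is the weight of the computations that halt in fewer than $t$ steps, then
\begin{equation}
\label{eq:tails}
\Omega^X-\Omega^X_t\approx\tau^X(t).
\end{equation}

We need two known theorems, both in relativized form.

\begin{thm}[Nies \cite{nie:05,nie:17}; Hirschfeldt, Nies and Stephan \cite{hns:07}]
\label{thm:trivial}
The following are equivalent.
\begin{enumerate}
\item $A\oplus Y\lr Y$.
\item $K^Y(A[n])\leq K^Y(n)+O(1)$.
\item $A\leq_TY\oplus R$ for some $(A\oplus Y)$-random $R$.
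\item For every bounded nondecreasing $Y$-computable sequence of rationals $\beta_s$, there is a $Y$-computable approximation $A_s$ to $A$ with $\sum_s(\beta_s-\beta_{x_s})<\infty$. Here $x_s$ is the least $x<s$ with $A_s(x)\neq A_{s-1}(x)$, and $x_s=s$ if there is none.
\item The condition in {\rm(4)} holds for $\beta_s=\Omega^Y_s$.
\end{enumerate}
\end{thm}

In this case we say that $A$ is \emph{trivial over} $Y$. The sets that are trivial over $Y$ form a Turing ideal, which depends only on the $\LR$ degree of $Y$.

\begin{thm}[Barmpalias and Lewis-Pye \cite{blp:17}]
\label{thm:blp}
Let $\alpha_s$ and $\beta_s$ be nondecreasing $Y$-computable sequences of rationals with limits $\alpha$ and $\beta$, where $\alpha$ is $Y$-random. Then $(\beta-\beta_s)/(\alpha-\alpha_s)$ has a finite limit, which depends only on $\alpha$ and $\beta$.
\end{thm}

(This is stated in \cite{blp:17} for random $\beta$. For the general case, pass to $\alpha+\beta$.)

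\begin{defn}
Let $A\lr Y$. We say that $Y$ is \emph{near} $A$ if $\tau^Y\lesssim\tau^A$. We say that $A$ is \emph{tight in} $Y$ if, for some $c$, there are infinitely many $u$ with $\m^Y(u)\leq c\,\m^A(u)$.
\end{defn}

If $Y$ is near $A$, then $A$ is tight in $Y$. If $D\leq_TY$, then $Y$ is near $D$ if and only if $\Omega^D$ is $Y$-random. Indeed, by \eqref{eq:tails}, one direction is Theorem~\ref{thm:blp}, and the other is the preservation of randomness under Solovay reducibility. In particular, the sets near $\emptyset$ are the low for $\Omega$ sets.

\begin{lem}
\label{lem:random}
Let $A$ and $B$ be sets.
\begin{enumerate}
\item $\int\m^{B\oplus z}(u)\,dz\lesssim\m^B(u)$.
\item If $A\lr B\oplus z$ for a non-null set of $z$, then $A\lr B$.
\item For a.e.\ $z$, $B\oplus z$ is near $B$. If $A\lr B$, then $A\oplus z\lr B\oplus z$ for a.e.\ $z$.
\item If $A$ is tight in $B$, then every member of $[A,B]$ is arithmetical in $A\oplus B$, and $A$ is tight in $B\oplus z$ for a.e.\ $z$.
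\end{enumerate}
\end{lem}

\begin{proof}
The integral in (1) is summable and lower semicomputable in $B$. For (2), one constant witnesses $\m^A\lesssim\m^{B\oplus z}$ on a set of positive measure, and we integrate. Both parts of (3) follow from van Lambalgen's theorem.

For (4), let $S$ be the infinite set of $u$ with $\m^B(u)\leq c\,\m^A(u)$. If $Y\in[A,B]$, then for $u\in S$,
\[
\m^B(\seq{u,Y[u]})\gtrsim\m^Y(\seq{u,Y[u]})\gtrsim\m^A(u)\gtrsim\m^B(u)\gtrsim\sum_\sigma\m^B(\seq{u,\sigma}).
\]
So $Y$ is a path through a tree which is arithmetical in $A\oplus B$ and has boundedly many nodes at the levels in $S$. Such a tree has finitely many paths, all of them arithmetical in $A\oplus B$. The last assertion follows from (1) and Fatou's lemma along $S$.
\end{proof}

By (4), every $\LR$ degree is countable. The next lemma shows that $\lr$ can be tested on initial segments.

\begin{lem}
\label{lem:pay}
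If $\sum_{\ell\geq n}\m^Z(A[\ell])\gtrsim\tau^A(n)$, then $A\lr Z$.
\end{lem}

\begin{proof}
By \eqref{eq:tails}, fix a rational $c>0$ with $\sum_{\ell\geq n}\m^Z(A[\ell])>c(\Omega^A-\Omega^A_n)$ for all $n$. A \emph{request} is a pair $(\rho,p)$ such that $U^\rho(p)$ halts in exactly $|\rho|$ steps. Its price is $c2^{-|p|}$. Whenever the approximation to $\m^Z(\sigma)$ increases, use the increment to pay toward the unpaid requests $(\rho,p)$ with $\rho\sqsubseteq\sigma$, longest $\rho$ first, and discard any remainder. Let $f(u)$ be the total paid toward requests with output $u$. Then $f\lesssim\m^Z$.

Suppose that a request $(A[n],p)$ is never paid in full. Then all of $\sum_{\ell\geq n}\m^Z(A[\ell])$ is spent on requests $(A[k],p')$ with $k\geq n$. This is impossible, as their total price is $c(\Omega^A-\Omega^A_n)$. Hence $f\geq c\,\m^A$.
\end{proof}

Let $\alpha_s$ be a nondecreasing sequence in $[0,1)$ converging to an irrational $\alpha$, with every $\alpha_s$ rational. Put $w_s=\alpha_{s+1}-\alpha_s$ and $T(t)=\alpha-\alpha_t$. The \emph{weight} and \emph{upper density} of $M\subseteq\omega$ are
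\[
w(M)=\sum_{s\in M}w_s,\qquad \ud(M)=\limsup_t\frac{w(M\cap[t,\infty))}{T(t)}.
\]

\begin{lem}
\label{lem:density}
Suppose that the $\alpha_s$ are $Y$-computable, that $\alpha$ is $Y$-random, and that $\sigma_s$ is a $Y$-computable sequence of strings. If there is a $\delta>0$ such that
\[
\ud\{s:A[n]\sqsubseteq\sigma_s\sqsubseteq A\}>\delta\quad\text{for all }n,
\]
then $\alpha$ is $(A\oplus Y)$-random.
\end{lem}

\begin{proof}
Let $O^X_k$ be a nested universal test on $\mathbb R$ relative to $X\oplus Y$. Write $O^X_k=\bigcup_nO^{X[n]}_k$, where $O^\sigma_k$ is a finite union of rational open intervals, increasing in $\sigma$ and computed by $Y$. Suppose that $\alpha\in\bigcap_kO^A_k$. For $p\in[\alpha_s,\alpha_{s+1})$, let $\kappa(p)$ be the largest $k\leq s$ with $p\in O^{\sigma_s}_k$, or $0$ if there is none. Elsewhere let $\kappa(p)=0$.

Consider two grids: the dyadic intervals of length at most $1$, and their translates by $1/3$. Every sufficiently short interval is contained in a grid interval at most six times as long (see \cite{ms:89}). Write $|J|=2^{-h(J)}$ for a grid interval $J$. Fix a rational $\eta$ with $0<\eta\leq\delta/12$, and an integer $c$ with $2^{-c}<\delta/6$. Call $J$ \emph{$k$-heavy} if
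\[
\mu\{p\in J:k+c<\kappa(p)\leq h(J)+c\}>\eta|J|.
\]
This is a $Y$-c.e.\ property.

We claim that for each $k$, the real $\alpha$ lies in arbitrarily short $k$-heavy intervals. Take $n$ with $\alpha\in O^{A[n]}_{k+c+1}$. For infinitely many $t$, the points of $[\alpha_t,\alpha)$ whose stage $s$ satisfies $A[n]\sqsubseteq\sigma_s\sqsubseteq A$ have measure more than $\delta T(t)$. If $t$ is large, they all have $\kappa(p)>k+c$. Let $J\supseteq[\alpha_t,\alpha]$ be a grid interval with $|J|\leq6T(t)$. Those of our points with $\kappa(p)>h(J)+c$ lie in $O^A_{h(J)+c+1}$, which has measure less than $\delta|J|/12$. So $J$ is $k$-heavy. Since $k$-heaviness gets stronger as $k$ grows, one of the grids works for every $k$. From now on we use only that grid.

A \emph{descent} is a sequence $J_1\supseteq\dots\supseteq J_j$ in which $J_1$ is $0$-heavy and each $J_{i+1}$ is $h(J_i)$-heavy. Let $V_j$ be the union of the last terms of the descents of length $j$. The $V_j$ are decreasing, their interiors are uniformly $\Sigma^0_1(Y)$, and $\alpha$ is in all of these interiors.

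Let $\mathcal J_i$ be the set of maximal intervals among the last terms of descents of length $i$. For $J\in\mathcal J_i$, let $k(J)=h(J')$, where $J'$ is the member of $\mathcal J_{i-1}$ containing $J$; if $i=1$, let $k(J)=0$. Then $J$ is $k(J)$-heavy. The sets
\[
\{p\in J:k(J)+c<\kappa(p)\leq h(J)+c\},\qquad i\geq1,\ J\in\mathcal J_i,
\]
are pairwise disjoint, because intersecting intervals from different levels use disjoint ranges of $\kappa$. Therefore $\eta\sum_i\mu(V_i)\leq1$, and $\mu(V_j)\leq1/(\eta j)$. This contradicts the $Y$-randomness of $\alpha$.
\end{proof}

\begin{thm}
\label{thm:join}
If $A\lr Y$ and $\liminf_t\tau^Y(t)/\tau^A(t)<\infty$, then $A$ is trivial over $Y$ and $Y$ is near $A$.
\end{thm}

\begin{proof}
List the halting computations of $U^Y$ in order of running time. Let $w_s$ be the weight of the $s$th one and $\sigma_s$ its output. The computations with running time at least $t$ have weight $\approx\tau^Y(t)$. Among them, those with output $A[\ell]$ for some $\ell\geq t$ have weight
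\[
\sum_{\ell\geq t}\m^Y(A[\ell])\gtrsim\sum_{\ell\geq t}\m^A(A[\ell])\gtrsim\tau^A(t).
\]
So Lemma~\ref{lem:density} applies, and $\Omega^Y$ is $(A\oplus Y)$-random. Thus $\tau^{A\oplus Y}\lesssim\tau^Y$. By Theorem~\ref{thm:blp} relative to $A\oplus Y$, the ratio $(\Omega^A-\Omega^A_t)/(\Omega^Y-\Omega^Y_t)$ converges, and by hypothesis its limit is positive. Thus $\tau^Y\lesssim\tau^A$. Now
\[
\sum_{\ell\geq n}\m^Y((A\oplus Y)[\ell])\gtrsim\sum_{\ell\geq n}\m^Y(A[\ell])\gtrsim\tau^A(n)\gtrsim\tau^{A\oplus Y}(n),
\]
and Lemma~\ref{lem:pay} gives $A\oplus Y\lr Y$.
\end{proof}

\begin{cor}
\label{cor:join}
Let $Y$ be near $D$. If $D\lr A\lr W\lr Y$, then $A$ is trivial over $W$. Consequently $[D,Y]$ is closed under $\oplus$, which gives least upper bounds in $[D,Y]$.
\end{cor}

\begin{proof}
We have $\tau^W\lesssim\tau^Y\lesssim\tau^D\lesssim\tau^A$.
\end{proof}

Taking $D=\emptyset$, we see that $A\lr Y$ implies $A\oplus Y\eqlr Y$ whenever $Y$ is low for $\Omega$. For $K$-trivial $A$ this is due to Greenberg, Miller, Monin and Turetsky \cite{gmmt:18}. Miller \cite{mil:09} had shown that $A\leq_TY'$.

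\section{Recovering a Set from Its Label}
\label{sec:recover}

In this section we fix a set $D$. Weights and densities are taken with respect to $\alpha_s=\Omega^D_s$, with limit $\alpha=\Omega^D$.

We first turn triviality into a reduction that can be iterated. Identify each set and each string with its graph, a subset of $\omega\times2$. An \emph{operator} $\Gamma$ is a $D$-c.e.\ set of \emph{axioms} $(\eta,n,i,s,q)$, where $\eta$ is a string, $i<2$ and $q$ is rational. For $Y\subseteq\omega\times2$ and $r\in\omega\cup\{\infty\}$, let
\[
\Gamma_r(Y)=\{(n,i):\text{some }(\eta,n,i,s,q)\in\Gamma\text{ has }\eta\subseteq Y,\ s\leq r\text{ and }\alpha_{r+1}<q\},
\]
where $\alpha_{\infty+1}=\alpha$. Each $\Gamma_r$ is monotone. An axiom that applies at $r=\infty$ applies at all large $r$.

\begin{lem}
\label{lem:gate}
Let $Y\geq_TD$ be near $D$, let $A$ be trivial over $Y$, and let $0<\epsilon<1$. There is an operator $\Gamma$ with $\Gamma_\infty(Y)=A$ and $\ud\{r:\Gamma_r(Y)\nsubseteq A\}<\epsilon$.
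\end{lem}

\begin{proof}
Let $\delta=\epsilon/9$. We first find a $Y$-computable sequence of strings $\gamma_s$, with $|\gamma_s|=s$, which converges to $A$ and for which $M=\{s:\gamma_s\not\sqsubseteq A\}$ has $\ud(M)<\delta$.

Take an approximation $A_s$ as in Theorem~\ref{thm:trivial}(4), for $\beta_s=\alpha_s+\Omega^Y_s$. Let $N_k(s)$ be the number of $j\in(s,k]$ with $A_j[s]\neq A_{j-1}[s]$, and let $N(s)=\lim_kN_k(s)$. Then $\sum_sw_sN(s)<\infty$. Let $E$ be the set of $\seq{x,i}$ such that $A_s(x)$ changes more than $i$ times. Its natural enumeration does not change below $x_s$ at stage $s$, so $E$ is trivial over $Y$ by Theorem~\ref{thm:trivial}(5). Hence $\alpha$ is $(E\oplus Y)$-random. Since $N\leq_TE\oplus Y$, Theorem~\ref{thm:blp} shows that $\sum_{s\geq t}w_sN(s)/T(t)$ has a limit $C$.

Fix a rational $C'\in(C-\delta,C)$, and $s_0$ such that this ratio exceeds $C'$ for all $t\geq s_0$. Given $s_i$, the oracle $Y$ can find $k_i\geq s_{i+1}>s_i$ with
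\[
\sum_{s_i\leq s<s_{i+1}}w_s(N_{k_i}(s)-C')>0.
\]
For $s\in[s_i,s_{i+1})$, let $\gamma_s=A_{k_i}[s]$. If such an $s$ is in $M$, then $N(s)>N_{k_i}(s)$. So
\[
w(M\cap[s_i,\infty))\leq\sum_{s\geq s_i}w_s(N(s)-C')=(C-C'+o(1))T(s_i).
\]
By Theorem~\ref{thm:blp}, applied to two approximations of $\alpha$, we have $T(s_{i+1})/T(s_i)\to1$. Thus $\ud(M)<\delta$.

Fix $t_0\geq s_0$ with $w(M\cap[t,\infty))\leq\delta T(t)$ for all $t\geq t_0$. Put $(\eta,n,i,s,2\alpha_s-\alpha_t)$ into $\Gamma$ whenever $t_0\leq t<s$, $n<t$, and our procedure with oracle $\eta$ computes $\gamma_{t'}(n)=i$ for all $t'\in[t,s)$. For each $n$, taking $t$ large and then $s$ large shows that $(n,A(n))\in\Gamma_\infty(Y)$. If an axiom with $i\neq A(n)$ applies to $Y$ at $r$, then $[t,s)\subseteq M$, and so $M$ has more than half of the weight of $[t,r]$. This is impossible for $r=\infty$. Hence $\Gamma_\infty(Y)=A$.

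Finally, consider the finite $r\geq t_1$ with $\Gamma_r(Y)\nsubseteq A$, and the corresponding intervals $[t,r]$. Each of them satisfies $T(t)\leq2\delta T(t)+T(t_1)$, so $T(t)\leq2T(t_1)$. A finite family of intervals has a subfamily with the same union that covers no point more than twice. Therefore these $r$ have total weight at most $4\delta\cdot2T(t_1)$.
\end{proof}

For $x\in2^\omega$ and $v\in\F^M$, define $x_v\in2^\omega$ by $x_v(n)=\sum_{j<M}v_j\,x(Mn+j)$. If $x$ is uniformly distributed and some vectors $v$ are linearly independent, then the corresponding $x_v$ are independent and uniformly distributed. Let $a^0(n)=a(2n)$ and $a^1(n)=a(2n+1)$, and put
\[
G(a,b,c)=(a+c)^0+(b+c)^1.
\]
The map $G$ is computable and measure preserving. For $u,v,v'\in\F^M$,
\begin{equation}
\label{eq:G}
G(x_{v+u},x_{v'+u},x_u)=x_{(v,v')},\qquad\text{where }(v,v')\in\F^{2M}.
\end{equation}

\begin{defn}
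A \emph{labelling over $D$} is a Borel map $L\colon2^\omega\to2^\omega$, injective on a conull Borel set, such that $L(z)(0)=z(0)$ for all $z$ and the following hold.
\begin{enumerate}
\item[(L1)] For a.e.\ $z$, $L(z)$ computes $D$ and is near $D$.
\item[(L2)] For each $v\neq0$ and a.e.\ $x$, $L(x_v)$ is trivial over $L(x)$.
\item[(L3)] For a.e.\ $(a,b,c)$, the set $Y=L(a)\oplus L(b)\oplus L(c)$ is near $D$, and $L(G(a,b,c))$ is trivial over $Y$.
\end{enumerate}
\end{defn}

\begin{thm}
\label{thm:recover}
If $L$ is a labelling over $D$, then the set of $x$ that are trivial over $L(x)$ has measure greater than $1/2$.
\end{thm}

\begin{proof}
Let $\epsilon=10^{-5}$. For a.e.\ triple $(a,b,c)$, some operator satisfies Lemma~\ref{lem:gate} for $Y=L(a)\oplus L(b)\oplus L(c)$ and $A=L(G(a,b,c))$. Finitely many operators suffice outside a set of measure $\epsilon/2$. The triple is almost everywhere a Borel function of $Y$. So, outside a further set of measure $\epsilon/2$, a suitable operator can be chosen by looking at an initial segment of $Y$ of a fixed length. Adding these initial segments to the axioms, we obtain one operator $\Gamma$ that works outside a set of measure $\epsilon$.

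Say that a subset of $\omega\times2$ is \emph{$r$-correct for} a set $A$ if it is contained in $A$, when $r<\infty$, or equal to $A$, when $r=\infty$. Let $E_r$ be the set of triples for which $\Gamma_r(Y)$ is not $r$-correct for $L(G(a,b,c))$. Then $\mu(E_\infty)\leq\epsilon$, and Fatou's lemma gives $\limsup_t\sum_{r\geq t}w_r\mu(E_r)/T(t)\leq2\epsilon$. Hence
\begin{equation}
\label{eq:goodr}
\ud\{r:\mu(E_r)>1/100\}<1/100.
\end{equation}

Fix $x$ and $r$. For $M=32,64,128,\dots$ and $v\in\F^M$, we define $f_M(v)\subseteq\omega\times2$. Let $f_{32}(v)=L(x_v)$ for $v\neq0$, and $f_{32}(0)=\emptyset$. Let $f_{2M}(v,v')$ consist of the pairs that belong to
\[
\Gamma_r\bigl(f_M(v+u)\oplus f_M(v'+u)\oplus f_M(u)\bigr)
\]
for more than half of all $u\in\F^M$. Let $e_j$ be the $j$th unit vector. Put $(j,i)$ into $\Psi_r(x)$ if there is an $M>j$ such that, for more than half of all $v\in\F^M$, there are $(0,i_1)\in f_M(v)$ and $(0,i_2)\in f_M(v+e_j)$ with $i=i_1+i_2$.

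\medskip\noindent\emph{Claim.} If $\mu(E_r)\leq1/100$, then $\Psi_r(x)$ is $r$-correct for $x$ with probability at least $0.99$.

\medskip
Call $(p,q,u)\in(\F^M)^3$ \emph{faulty} if $(x_p,x_q,x_u)\in E_r$. The proportion of linearly dependent $k$-tuples of vectors is at most $2^{k-M}$. So the proportion of faulty triples has mean at most $1/100+2^{3-M}$ and variance at most $2^{6-M}$. By Chebyshev's inequality, it exceeds $1/48$ with probability at most $2^{20-M}$. Thus, with probability at least $0.99$, it is at most $1/48$ for every $M$. Assume that this is the case.

Call $v$ \emph{bad} if $f_M(v)$ is not $r$-correct for $L(x_v)$. We show by induction that at most $1/12$ of the vectors in $\F^M$ are bad. This is clear for $M=32$. Given $(v,v')$, at most $1/4$ of all $u$ make one of $v+u$, $v'+u$, $u$ bad. If fewer than $1/4$ of all $u$ make $(v+u,v'+u,u)$ faulty, then by \eqref{eq:G} more than half of the votes are $r$-correct for $L(x_{(v,v')})$, and $(v,v')$ is not bad. By Markov's inequality, this holds for all but $1/12$ of the pairs $(v,v')$, which completes the induction.

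For each $j<M$, neither $v$ nor $v+e_j$ is bad for at least $5/6$ of all $v$. Since $L(x_v)(0)+L(x_{v+e_j})(0)=x(j)$, the claim follows.

\medskip
By the claim and \eqref{eq:goodr}, the expected value of $w\{r\geq t:\Psi_r(x)\subseteq x\}/T(t)$ is at least $0.98$ for all large $t$. So by Fatou's lemma, with probability at least $0.97$ we have both
\[
\Psi_\infty(x)=x\qquad\text{and}\qquad\ud\{r:\Psi_r(x)\subseteq x\}>0.
\]
Fix such an $x$, outside the null sets in (L1) and (L2). Let $W$ be the join of $L(x)$ and the $L(x_v)$ for nonzero $v\in\F^{32}$. Then $W\eqlr L(x)$, $D\leq_TW$, and $\alpha$ is $W$-random. Since $\Psi_\infty(x)$ is c.e.\ in $W\oplus\alpha$, we have $x\leq_TW\oplus\alpha$.

Compute the part of $\Psi_r(x)$ that uses only the first $r$ axioms of $\Gamma$ and only levels $M\leq r$. Let $\sigma_r$ be the longest string on whose domain this part is a function with graph $\sigma_r$. The sequence $\sigma_r$ is $W$-computable. If $\Psi_r(x)\subseteq x$, then $\sigma_r\sqsubseteq x$. Each member of $\Psi_\infty(x)$ depends on finitely many axioms, so for each $n$, all sufficiently large such $r$ also have $x[n]\sqsubseteq\sigma_r$. By Lemma~\ref{lem:density}, $\alpha$ is $(x\oplus W)$-random. By Theorem~\ref{thm:trivial}(3), $x$ is trivial over $W$, and hence over $L(x)$.
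\end{proof}

\section{Working with an Automorphism}
\label{sec:auto}

For the rest of the paper, $\pi$ is an arbitrary automorphism of the $\LR$ degrees. All of our results apply equally to $\pi^{-1}$.

\begin{defn}
$\pi$ is \emph{regular at} $B$ if there is a set $P$ such that, for a.e.\ $z$, every member of $[\pi B,\pi(B\oplus z)]$ is arithmetical in $P\oplus z$.
\end{defn}

Regularity gives countably many Borel candidates for $\pi(B\oplus z)$, but the choice among them might not be measurable. To rule this out, we generate an infinite sequence of degrees from finitely many parameters, in the manner of Shore \cite{sho:81}.

\begin{lem}
\label{lem:borel}
If $\pi$ is regular at $B$, then there is a Borel map $F$ such that $F(z)\eqlr\pi(B\oplus z)$ for a.e.\ $z$.
\end{lem}

\begin{proof}
Let $H_i(z)$ be the $i$th set arithmetical in $P\oplus z$. Write $z=\bigoplus_nz_n$, and for $i<2$ let
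\[
e_i=\bigoplus_{n\equiv i\ (2)}(z_n+z_{n+1}),\qquad f_i=\bigoplus_{n\equiv i\ (2)}z_{n+1}.
\]
For a.e.\ $z$, whenever $n\equiv i\pmod2$, we have
\begin{equation}
\label{eq:succ}
B\oplus z_{n+1}\eqlr\bigl((B\oplus z_n)\vee(B\oplus e_i)\bigr)\wedge(B\oplus f_i),
\end{equation}
where the join and meet are taken in $[B,B\oplus z]$. Indeed, by Corollary~\ref{cor:join}, the join is $B\oplus z_{n+1}\oplus e_i$. Also, $f_i$ consists of $z_{n+1}$ and a part $f'$ which is independent of $(z_{n+1},e_i)$. The interval $[B,B\oplus z_{n+1}\oplus e_i]$ is almost surely countable. By Lemma~\ref{lem:random}(2), for a.e.\ $f'$, each of its members that is below $B\oplus z_{n+1}\oplus f'$ is below $B\oplus z_{n+1}$.

The images under $\pi$ satisfy \eqref{eq:succ} in $[\pi B,\pi(B\oplus z)]$. This interval lies in the countable partial order formed by the sets $H_i(z)$, whose diagram is a Borel function of $z$. So the sequence $\pi(B\oplus z_n)$ is produced by a Borel recursion from seven of the $H_i(z)$, representing the images of $B$, $B\oplus z$, $B\oplus z_0$, $B\oplus e_i$ and $B\oplus f_i$. Running the recursion on all $7$-tuples of indices gives Borel maps $Y_{k,n}$ such that, for a.e.\ $z$,
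\begin{equation}
\label{eq:seq}
\exists k\,\forall n\ \bigl(Y_{k,n}(z)\eqlr\pi(B\oplus z_n)\bigr).
\end{equation}

Let $A_i=\{z:H_i(z)\eqlr\pi(B\oplus z)\}$, and let $\widehat A_i\supseteq A_i$ be a Borel set such that every Borel subset of $\widehat A_i\setminus A_i$ is null. We claim that
\[
Q=\{z\in\widehat A_i\cap\widehat A_j:H_i(z)\not\eqlr H_j(z)\}
\]
is null for all $i$ and $j$. Suppose not. Consider the Borel set $\mathcal R$ of all pairs $(z,s)\in2^\omega\times\{i,j\}^\omega$ such that
\[
\exists k\,\forall n\ \bigl(z_n\in Q\Rightarrow Y_{k,n}(z)\eqlr H_{s(n)}(z_n)\bigr).
\]
For each $s$, the set $\prod_n(Q^c\cup A_{s(n)})$ has outer measure $1$, since each factor does. By \eqref{eq:seq}, the section of $\mathcal R$ at $s$ therefore has measure $1$. On the other hand, a.e.\ $z$ has $z_n\in Q$ for infinitely many $n$. For such a $z$, each $k$ determines infinitely many values of $s$, so the section at $z$ is null for the fair coin measure on $\{i,j\}^\omega$. This contradicts Fubini's theorem and proves the claim.

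Now let $F(z)=H_i(z)$ for the least $i$ with $z\in\widehat A_i$, and $F(z)=\emptyset$ if there is no such $i$. The $A_j$ cover almost everything, so $F$ is as required.
\end{proof}

We do not know in advance that $F(z)$ is near $\pi B$. Self-similarity provides a substitute.

\begin{lem}
\label{lem:speed}
For $F$ as in Lemma~\ref{lem:borel} and a.e.\ $(z_0,z_1)$, the set $F(z_0\oplus z_1)$ is near $F(z_0)$, and $F(z_0)$ is trivial over $F(z_0\oplus z_1)$.
\end{lem}

\begin{proof}
Let $g_t(z)=\log\tau^{F(z)}(t)$ and $\Phi_t(q)=\mu\{z:g_t(z)\leq q\}$. Fix $\eta\in(0,1/2)$ and let $\epsilon=\eta(1-\eta)/2$. Almost surely $F(z_i)\lr F(z_0\oplus z_1)$ for both $i$. So there is a $c>0$ such that, with probability at least $1-\epsilon$, we have $g_t(z_i)\leq g_t(z_0\oplus z_1)+c$ for both $i$ and all $t$. By independence,
\[
\Phi_t(q-c)\leq\Phi_t(q)^2+\epsilon.
\]
If $\Phi_t(q)\in[\eta,1-\eta]$, it follows that $\Phi_t(q-c)\leq\Phi_t(q)-\epsilon$. Let $q_t$ be the least integer with $\Phi_t(q_t)\geq1-\eta$, and let $C=1+c\lceil1/\epsilon\rceil$. Then $\Phi_t(q_t-C)\leq\eta$, so $g_t\in(q_t-C,q_t]$ with probability at least $1-2\eta$.

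Hence, for each $t$, we have $g_t(z_0\oplus z_1)-g_t(z_0)\leq C$ with probability at least $1-4\eta$. By Fatou's lemma, with probability at least $1-4\eta$ this happens for infinitely many $t$. As $\eta$ is arbitrary, Theorem~\ref{thm:join} applies almost surely.
\end{proof}

\begin{thm}
\label{thm:regular}
If $\pi$ is regular at $B$, then $B\lr\pi B$.
\end{thm}

\begin{proof}
Take $F$ from Lemma~\ref{lem:borel}. For a.e.\ $z_0$, put $B_0=B\oplus z_0$, $D=F(z_0)$ and $L(z)=D\oplus F(z_0\oplus z)$. By Lemma~\ref{lem:speed} and Fubini's theorem, $D\eqlr\pi B_0$, and for a.e.\ $z$, the set $L(z)\eqlr\pi(B_0\oplus z)$ is near $D$.

Since $\LR$ degrees are countable, $L$ is countable-to-one on a conull Borel set. By the Lusin--Novikov theorem, that set splits into Borel pieces on which $L$ is injective. Prefix $L(z)$ by $z(0)0^i1$, where $i$ is the number of the piece containing $z$ (say $i=0$ off the conull set). This changes no degrees.

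We check that $L$ is now a labelling over $D$. We have (L1), and (L2) follows from Corollary~\ref{cor:join}, since $L(x_v)\in[D,L(x)]$. For (L3), let $Y=L(a)\oplus L(b)\oplus L(c)$ and $Y^*=L(a\oplus b\oplus c)$. Almost surely, $L(a)$, $L(b)$, $L(c)$ and $L(G(a,b,c))$ lie in $[D,Y^*]$, so they are trivial over $Y^*$ and $Y\in[D,Y^*]$. Then $\pi^{-1}Y$ is an upper bound of $B_0\oplus a$, $B_0\oplus b$ and $B_0\oplus c$ in $[B_0,B_0\oplus a\oplus b\oplus c]$. By Corollary~\ref{cor:join}, it is the top of that interval. So $Y\eqlr Y^*$, which gives (L3).

By Theorem~\ref{thm:recover}, there is a set of $x$ of positive measure for which $x$ is trivial over $L(x)$ and $x+B$ is trivial over $L(x+B)$. Since $B_0\oplus x\equiv_TB_0\oplus(x+B)$, we almost surely have $L(x)\eqlr L(x+B)$. So for these $x$, the set $B=x+(x+B)$ is trivial over $L(x)$. In particular $B\lr\pi(B_0\oplus x)$, that is, $\pi^{-1}B\lr B\oplus z_0\oplus x$. Two applications of Lemma~\ref{lem:random}(2) remove $x$ and then $z_0$, leaving $\pi^{-1}B\lr B$.
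\end{proof}

\begin{cor}
\label{cor:descent}
Suppose that $A$ is tight in $Z$, that $\pi$ fixes $Z$, and that $\pi$ fixes $Z\oplus z$ for a.e.\ $z$. Then $\pi$ fixes $A$.
\end{cor}

\begin{proof}
Let $B=\pi^{-1}A$, so $B\lr Z$. By Lemma~\ref{lem:random}, for a.e.\ $z$ we have $\pi(B\oplus z)\lr\pi(Z\oplus z)\eqlr Z\oplus z$, and every member of $[A,Z\oplus z]$ is arithmetical in $A\oplus Z\oplus z$. So $\pi$ is regular at $B$, and $\pi^{-1}A\lr A$ by Theorem~\ref{thm:regular}. In the same way, $\pi A\lr A$. Thus $\pi$ fixes $A$.
\end{proof}

\section{Working with Low for $\Omega$ Sets}
\label{sec:low}

To obtain a first instance of regularity, we code arbitrary sets by fixed parameters. The following lemma is a relative of the constructions of perfect trees of random sets by Chong, Li, Wang and Yang \cite{clwy:19}. For an array of sets $C=\seq{C_{n,i}:n\in\omega,\ i<2}$ and a set $S$, let $C^S=\bigoplus_nC_{n,S(n)}$.

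\begin{lem}
\label{lem:cube}
There is a nonempty $\Pi^0_1$ class $\mathcal C$ of arrays such that, for all $C\in\mathcal C$, all $S$ and all $n$, we have $C_{n,1}\lr C^S$ if and only if $n\in S$.
\end{lem}

\begin{proof}
Let $R^W_d=\{X:\forall\ell\ K^W(X[\ell])\geq\ell-d\}$, which has measure at least $1-2^{-d}$. Let $\epsilon_0=1$ and $\epsilon_{n+1}=\epsilon_n^2/2$, and choose $d_n$ computably with $2^{n+1-d_n}\leq\epsilon_{n+1}$. Let $\mathcal C$ consist of the arrays such that
\begin{equation}
\label{eq:cube}
C_{n,1-S(n)}\in R^{C^S}_{d_n}\quad\text{for all $S$ and $n$.}
\end{equation}
By compactness, $\mathcal C$ is $\Pi^0_1$. If $n\in S$, then $C_{n,1}\leq_TC^S$. If $n\notin S$, then $C_{n,1}$ is $C^S$-random, so $C_{n,1}\nlr C^S$.

To see that $\mathcal C\neq\emptyset$, we choose the pairs $(C_{n,0},C_{n,1})$ in turn. Let $P_n$ be the closed set of sequences $x=(x_n,x_{n+1},\dots)$ such that the conditions \eqref{eq:cube} with index less than $n$ hold for all $S$, when the columns of $C^S$ from $n$ on are replaced by $x$. We maintain $\mu(P_n)\geq\epsilon_n$. Pick $C_{n,0}$, $C_{n,1}$ and $x'=(x_{n+1},\dots)$ independently at random. By the Cauchy--Schwarz inequality, both $(C_{n,i},x')$ lie in $P_n$ with probability at least $\epsilon_n^2$. One of the $2^{n+1}$ new conditions fails with probability at most $\epsilon_{n+1}$. So some pair gives $\mu(P_{n+1})\geq\epsilon_{n+1}$. Since every $P_n$ is nonempty and the conditions are closed, the resulting array is in $\mathcal C$.
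\end{proof}

\begin{thm}
\label{thm:low}
$\pi$ fixes every low for $\Omega$ set.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:bl}, $\pi$ and $\pi^{-1}$ preserve lowness for $\Omega$. First let $Z$ be low for $\Omega$ and compute some $C\in\mathcal C$. Put $B=\pi^{-1}Z$ and $P=B\oplus\bigoplus_n\pi^{-1}C_{n,1}$.

For a.e.\ $z$, the sets $B\oplus z$ and $Y=\pi(B\oplus z)$ are low for $\Omega$. Since $C\lr Y$, Corollary~\ref{cor:join} gives $C\oplus Y\lr Y$, and hence $C^Y\lr Y$. Then $W=\pi^{-1}C^Y$ is below $B\oplus z$, so it is arithmetical in $B\oplus z$ by Lemma~\ref{lem:random}(4). By Lemma~\ref{lem:cube},
\[
n\in Y\iff\pi^{-1}C_{n,1}\lr W.
\]
So $Y$ is arithmetical in $P\oplus z$, and by Lemma~\ref{lem:random}(4), so is every set below $Y$. Thus $\pi$ is regular at $B$, and $\pi^{-1}Z\lr Z$. In the same way $\pi Z\lr Z$, so $\pi$ fixes $Z$.

Now let $A$ be any low for $\Omega$ set. We use the basis theorem for preserving randomness \cite{dhmn:05,rs:15}: if $R$ is $A$-random, then every nonempty $\Pi^0_1(A)$ class has a member $C$ such that $R$ is $(A\oplus C)$-random. It provides $C\in\mathcal C$ for which $Z=A\oplus C$ is low for $\Omega$. By the first case, $\pi$ fixes $Z$, and it fixes $Z\oplus z$ for a.e.\ $z$. Since $Z$ is near $A$, Corollary~\ref{cor:descent} shows that $\pi$ fixes $A$.
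\end{proof}

\section{Working above $\emptyset''$}
\label{sec:cone}

In this section we show that a set computing $\emptyset''$ is determined by the low for $\Omega$ sets below it. A single low for $\Omega$ set cannot display a given large number $n$ at a small cost. Instead we code $n$ by the place where the members of a large family of such sets differ. Let $I_n=[8^n,8^{n+1})$.

\begin{lem}
\label{lem:lines}
For each $Y$ there is a $c>0$ with the following property. Suppose that $y_1,\dots,y_N$ are distinct sets that agree outside $I_n$, that $k\geq1$, and that $\m^Y(y_r[\ell])\geq\m(\ell)/k$ for all $r$ and all $\ell\geq8^{n+1}$. Then
\[
\m^Y(n)\geq c\left(\frac{N\tau(8^{n+1})}{2k}-3\sqrt{\tau(8^{n+1})}\right).
\]
\end{lem}

\begin{proof}
For each $\ell$ and $i$, use $Y$ to enumerate $S=S_{\ell,i}=\{\sigma\in2^\ell:\m^Y(\sigma)>2^{-i}\}$. Suppose that $s\geq1$ strings have appeared, and that for some $n$ with $8^{n+1}\leq\ell$, at least $\sqrt s$ unused ones agree outside $I_n$. Then declare these strings used, and give $n$ weight $2^{-i}$ for each of them. Repeat this as long as possible. The total weight given is at most $\sum_{\ell,i}2^{-i}|S_{\ell,i}|\leq2$. So for some $c>0$, $\m^Y(n)$ is at least $c$ times the weight given to $n$.

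Each such step increases the square root of the number of used strings by at least $1/2$, so there are at most $2\sqrt{|S|}$ steps. Suppose that $N$ members of $S$ agree outside $I_n$. Fewer than $\sqrt{|S|}$ of them stay unused, and a step taken for some $n'\neq n$ uses at most one of them. So at least $N-3\sqrt{|S|}$ of them are used for $n$.

For $\ell\geq8^{n+1}$, let $a_\ell=\m(\ell)/k$ and $b_\ell=\sum_{|\sigma|=\ell}\m^Y(\sigma)$, and choose $i$ with $2^{-i}<a_\ell\leq2^{1-i}$. Since $|S_{\ell,i}|\leq2^ib_\ell$, this set gives $n$ weight at least $Na_\ell/2-3\sqrt{a_\ell b_\ell}$. Sum over $\ell$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{thm}
\label{thm:lub}
If $\emptyset''\leq_TX$ and $X\nlr Y$, then there is a low for $\Omega$ set $y$ with $y\lr X$ and $y\nlr Y$. In other words, the degree of $X$ is the least upper bound of the low for $\Omega$ degrees below it.
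\end{thm}

\begin{proof}
Start with a $\Pi^0_1(\emptyset')$ class of $2$-random sets of measure more than $1/2$. As in Ku\v cera \cite{kuc:85}, remove the cylinder above $\sigma$ whenever the measure left in it is seen to be less than $2^{-2|\sigma|-3}$. This removes measure at most $1/4$. We obtain a nonempty $\Pi^0_1(\emptyset')$ class $\mathcal P$ of low for $\Omega$ sets, which has measure at least $2^{-2|\sigma|-3}$ above each initial segment $\sigma$ of a member.

Let such a $\sigma$ have length $p=8^n$. Averaging over the bits beyond $I_n$, we find at least $2^{8p}2^{-2p-3}\geq2^p$ members of $\mathcal P$ that extend $\sigma$ and agree outside $I_n$. For given values on $I_n$, the suitable common tails form a $\Pi^0_1(\emptyset')$ class. So $\emptyset''$ computes $2^p$ such members, uniformly in $\sigma$.

Using $\emptyset'$, assign to each $u$ a number $n(u)=\seq{u,i}$ with $\tau(8^{n(u)})<2^{-u}$. Then $\m^X(n(u))\gtrsim\m^X(u)\gtrsim u^{-2}$ and $\m^Y(n(u))\lesssim\m^Y(u)$. Since $X\nlr Y$, there is an infinite set of numbers $n$ along which
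\begin{equation}
\label{eq:ns}
\frac{\m^Y(n)}{\m^X(n)}\to0\qquad\text{and}\qquad\frac{\sqrt{\tau(8^n)}}{\m^X(n)}\to0.
\end{equation}

We construct $\emptyset''$-computable sets $y_1,y_2,\ldots\in\mathcal P$ such that, for one constant $c_0>0$,
\begin{equation}
\label{eq:cover}
\m^X(y_k[\ell])\geq c_0\m(\ell)\quad\text{for all $k$ and $\ell$.}
\end{equation}
Any $\emptyset''$-computable $y_1\in\mathcal P$ will do, and it determines $c_0$. Given $y_k$, let $y_{n,r}$, for $r<2^{8^n}$, be the family found above for $\sigma=y_k[8^n]$. Whenever $a\geq1$ is an integer with
\begin{equation}
\label{eq:adm}
(r+1)2^a\tau(8^n)<\m^X(n),
\end{equation}
give $y_{n,r}[\ell]$ weight $2^aa^{-2}\m(\ell)$ for every $\ell\geq8^n$. These weights are lower semicomputable in $X$, and their sum is at most $\sum_aa^{-2}$. So we can fix $a$ so large that $y_{n,r}$ satisfies \eqref{eq:cover} for all $n$ and $r$ satisfying \eqref{eq:adm}.

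Since $1/\tau(8^n)\lesssim64^n$, for large $n$ the number of such $r$ is at least $\m^X(n)/(2^a\tau(8^n))-1$. If they all had $\m^Y(y_{n,r}[\ell])\geq\m(\ell)/k$ for every $\ell$, then Lemma~\ref{lem:lines} would give
\[
\m^Y(n)\geq c_1\m^X(n)-c_2\sqrt{\tau(8^n)},
\]
with $c_1,c_2>0$ independent of $n$. By \eqref{eq:ns}, this fails for arbitrarily large $n$. So we can choose $y_{k+1}=y_{n,r}$ satisfying \eqref{eq:cover}, and $\ell_k$ with $\m^Y(y_{k+1}[\ell_k])<\m(\ell_k)/k$. We take $n$ so large that $8^n$ exceeds $k$ and all earlier $\ell_j$.

The limit $y$ of the $y_k$ is in $\mathcal P$, so it is low for $\Omega$. It satisfies \eqref{eq:cover}, so $\sum_{\ell\geq n}\m^X(y[\ell])\gtrsim\tau(n)\gtrsim\tau^y(n)$, and $y\lr X$ by Lemma~\ref{lem:pay}. Finally, $\m^y(y[\ell])\gtrsim\m(\ell)$, so the lengths $\ell_k$ show that $y\nlr Y$.
\end{proof}

\begin{cor}
\label{cor:cone}
$\pi$ fixes every set that computes $\emptyset''$.
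\end{cor}

\begin{proof}
Automorphisms preserve least upper bounds, so this follows from Theorems~\ref{thm:low} and~\ref{thm:lub}.
\end{proof}

\section{Fixing Every Degree}
\label{sec:all}

It remains to descend from the sets above $\emptyset''$. A strong oracle $E$ compresses far better than $D$ does. We extend $D$ by hiding just enough information in a random set to use up this advantage.

\begin{lem}
\label{lem:saturate}
Let $D$ be any set and let $E=D''$. There is a set $V$ such that $D\oplus(R+V)$ is tight in $E\oplus R$ for a.e.\ $R$.
\end{lem}

\begin{proof}
Choose an $E$-computable sequence $n_j$ with $n_{j+1}>2n_j$, such that $t_j=\tau^D(n_j)$ satisfies $t_{j+1}\leq t_j/(j+2)$. We first find numbers $r_j<2^{n_j}$ such that $\rho_j=\seq{r_0,\dots,r_j}$ has
\begin{equation}
\label{eq:rho}
\m^E(\rho_j)\approx t_j.
\end{equation}
For each sequence $\rho$ of length $j$ and each $r$ with $(r+1)t_j<\m^E(\rho)$, give the sequence $\rho r$ weight $t_j$. The total weight is at most $1$, so $\m^E(\rho r)\geq c_1t_j$ for these $r$, where $c_1>0$ is a constant. Also $\sum_r\m^E(\rho r)\leq c_2\m^E(\rho)$ for a constant $c_2$. If $\m^E(\rho)\geq2t_j$, then there are at least $\m^E(\rho)/(2t_j)$ such $r$, and one of them has
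\[
c_1t_j\leq\m^E(\rho r)\leq2c_2t_j.
\]
For large $j$ we have $c_1t_j\geq2t_{j+1}$ and $r<1/t_j<2^{n_j}$, and the sequence of $j$ zeros has weight at least $2t_j$ under $\m^E$. So we can start with sufficiently many zeros and continue by induction. This gives \eqref{eq:rho}.

Let $V$ contain $r_j$, written in binary, on $[n_j,2n_j)$, and be zero elsewhere. Let $n_j\leq\ell<n_{j+1}$. Each sequence $\rho$ of length $j+1$ with entries in the allowed ranges determines a string of length $\ell$ by the same rule. Give this string weight $\m^E(\rho)\m^D(\ell)/t_j$. The total over all $\rho$ and $\ell$ is at most $1$, so by \eqref{eq:rho},
\[
\m^E(V[\ell])\gtrsim\m^D(\ell).
\]
Conversely, $E$ computes $\rho_j$ from $V[\ell]$ when $2n_j\leq\ell<n_{j+1}$. So for large $j$,
\[
\sum_{2n_j\leq\ell<n_{j+1}}\m^E(V[\ell])\lesssim t_j\lesssim\tau^D(2n_j)-t_{j+1}=\sum_{2n_j\leq\ell<n_{j+1}}\m^D(\ell).
\]
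Hence $\m^E(V[\ell])\lesssim\m^D(\ell)$ on an infinite set of $\ell$.

For a.e.\ $R$, the set $A=D\oplus(R+V)$ is near $D$. Since $\m^{E\oplus R}(A[2\ell])\gtrsim\m^E(V[\ell])\gtrsim\m^D(\ell)$, Lemma~\ref{lem:pay} gives $A\lr E\oplus R$. For $u_\ell=(R+V)[\ell]$, we have $\m^A(u_\ell)\gtrsim\m^D(\ell)$ and $\m^{E\oplus R}(u_\ell)\lesssim\m^{E\oplus R}(V[\ell])$. By Lemma~\ref{lem:random}(1) and Fatou's lemma, for a.e.\ $R$ the last quantity is $\lesssim\m^D(\ell)$ on an infinite set of $\ell$. So $A$ is tight in $E\oplus R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D$ be any set, and take $E$ and $V$ from Lemma~\ref{lem:saturate}. By Corollary~\ref{cor:cone}, $\pi$ fixes every set that computes $E$. So by Corollary~\ref{cor:descent}, $\pi$ fixes $D\oplus(R+V)$ for a.e.\ $R$. Therefore $\pi D\lr D\oplus z$ for a.e.\ $z$, and $\pi D\lr D$ by Lemma~\ref{lem:random}(2). The same argument gives $\pi^{-1}D\lr D$, and hence $\pi D\eqlr D$.
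\end{proof}

\begin{cor}
The $\LK$ degrees are rigid.
\end{cor}

\begin{proof}
Combine Theorems~\ref{thm:kms} and~\ref{thm:main}.
\end{proof}

For the Turing degrees, rigidity is equivalent to biinterpretability with second order arithmetic \cite{sw:05}. Our proof does not produce first order definitions, and we leave open whether the $\LR$ degrees are biinterpretable with second order arithmetic.

\end{document}
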